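\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{assumption}{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\sto}{\Rightarrow}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title{Global Landau--Lifshitz dynamics of quantum ferromagnets on general graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive global weak solutions of the Landau--Lifshitz equation from the Schr\"odinger dynamics of the quantum Heisenberg ferromagnet with fixed spin on general weighted graphs. Of the graphs we only require that their Dirichlet forms converge, with compactness, to a strongly local form. Of the initial states we only require bounded rescaled energy. We show that, along subsequences, the law of the magnetization converges at all times to the law of a random weak solution which satisfies an energy inequality. The main difficulty is the spin current, whose quantum fluctuations are much larger than its mean. We control it by an operator inequality for two spins. As an application we treat the diluted ferromagnet on a supercritical percolation cluster, where the coefficient of the nonlinear equation is the effective conductivity divided by the density of the cluster.
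\end{abstract}

\maketitle

\section{Introduction}\label{sec_intro}

Let $V$ be a finite set, let $\omega_{xy}=\omega_{yx}\geq0$ be weights on pairs of points of $V$, and let $\sigma_x=(\sigma^1_x,\sigma^2_x,\sigma^3_x)$ denote the Pauli matrices acting on the factor $x$ of $(\C^2)^{\otimes V}$. We consider the spin-$\frac12$ Heisenberg ferromagnet, i.e.\ the Schr\"odinger equation
\begin{equation}\label{schr}
i\partial_t\psi=H\psi,\qquad H=\frac12\sum_{\{x,y\}}\omega_{xy}\,(1-\sigma_x\cdot\sigma_y).
\end{equation}
At low energy and on large scales the magnetization is expected to obey the Landau--Lifshitz (or Schr\"odinger map) equation \cite{LL,HH}
\begin{equation}\label{ll}
\partial_t m=m\times\Delta m,\qquad |m|=1,
\end{equation}
where $\Delta$ is the scaling limit of the graph Laplacian. For a randomly diluted lattice, linear spin wave theory predicts that $\Delta$ is the Euclidean Laplacian times the ratio of the effective conductivity to the density of the infinite cluster \cite{Kir}. Formally, \eqref{ll} is obtained by restricting \eqref{schr} to product states. However, \eqref{schr} entangles neighbouring spins, and its relevant time scale diverges with the size of the system.

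Rigorous derivations of Landau--Lifshitz equations from quantum dynamics are available in mean-field limits \cite{MPS,FKL} and in the large spin limit \cite{FKL}. For fixed spin and short range interaction, spin wave theory has been justified for the free energy \cite{CGS}, and recently for the evolution of two-magnon wave packets on a chain \cite{KNPP}. Both results concern small excitations of a constant magnetization. For classical spins, weak solutions of \eqref{ll} are obtained from the lattice in \cite{SSB}, and the damped equation with random coefficients is homogenized in \cite{ABMN}. Smooth solutions of \eqref{ll} can blow up \cite{MRR}, so a description valid for all times has to allow for weak solutions. A limit theorem of this type, which leads from a stochastic lattice gas to weak solutions of the Navier--Stokes equations, is due to Quastel and Yau \cite{QY}.

Here we prove such a theorem for the unitary dynamics \eqref{schr}, under hypotheses on the graphs which involve a single particle only. Suppose that the Dirichlet forms of a sequence of graphs converge, with compactness, to a strongly local form with generator $\Delta$. Then, for arbitrary states of bounded rescaled energy and for all times, every limit point of the law of the magnetization is a superposition of global weak solutions of \eqref{ll}, see Theorem~\ref{thm_conv}. No translation invariance, ellipticity or bound on the degrees is needed, and the states may be arbitrarily entangled. We know of no earlier result of this kind, even for the cubic lattice. The theorem concerns the distribution at each single time. It gives no rate, and it does not assert uniqueness of the limit.

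Two difficulties have no classical counterpart. First, $\sigma_x\cdot\sigma_x=3$, so that the constraint $|m|=1$ has to be deduced from the energy bound. For this we use the octopus inequality of Caputo, Liggett and Richthammer \cite{CLR}, in the way introduced by Alon and Kozma \cite{AK} and sharpened by Hermon, Kozma and Salez \cite{HKS}. Second, the current $\sigma_x\times\sigma_y$ and the gradient $\sigma_y-\sigma_x$ have fluctuations of order one even in a ground state, while their means are of the order of the mesh size. We show that the fluctuations cancel in $\sigma_x\times\sigma_y-u\times(\sigma_y-\sigma_x)$ if $u$ is a local average of the spins. Once the current is identified, we pass from a Liouville equation to trajectories by the superposition principle, as is done for bosonic mean-field limits in \cite{AN,AL}.

Section~\ref{sec_not} contains the hypotheses on the graphs and the notion of weak solution. Basic estimates for the spin system are collected in Section~\ref{sec_spin}, and the convergence theorem is proved in Section~\ref{sec_conv}. Section~\ref{sec_perc} is devoted to the diluted ferromagnet. Higher spins and a fractal example are treated in Section~\ref{sec_var}.

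\section{Notation and preliminaries}\label{sec_not}

Let $(X,\mu)$ be a probability space such that $L^2=L^2(X,\mu)$ is separable. We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the inner product and the norm of $L^2$. For each $n$ let $V_n$ be a partition of $X$ into $N=N_n$ sets of measure $1/N$, where $N_n\to\infty$. These sets are the vertices of a graph with weights $\omega_{xy}=\omega^n_{xy}\geq0$, which include the rescaling of time. Functions on $V_n$ are regarded as step functions on $X$, and $\pi_n$ is the orthogonal projection onto them.

Every pair of distinct vertices is given one orientation $e=(x,y)$. For a function $f$ on $V_n$ and a quantity $a_e$ defined on such pairs we set
$$
\nabla f=f(y)-f(x),\qquad \bar f=\tfrac12\big(f(x)+f(y)\big),\qquad \Sigma_n[a]=\frac1N\sum_e\omega_e\,a_e .
$$
We note the product rules
\begin{equation}\label{prod}
\nabla(fg)=\bar f\,\nabla g+\bar g\,\nabla f,\qquad \overline{fg}=\bar f\,\bar g+\tfrac14\nabla f\,\nabla g .
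\end{equation}
The graph Laplacian and its Dirichlet form are
$$
\Delta_nf(x)=\sum_y\omega_{xy}\big(f(y)-f(x)\big),\qquad \E_n(f,g)=\Sigma_n[\nabla f\,\nabla g]=-(f,\Delta_ng),
$$
and $\E_n(f)=\E_n(f,f)$. For vector valued or complex functions we sum over the real components.

Let $(\E,\F)$ be a Dirichlet form on $L^2$ with $1\in\F$ and $\E(1)=0$. Thus $\E$ is a densely defined, closed, nonnegative symmetric form with $\E(T\circ f)\leq\E(f)$ for every $1$-Lipschitz function $T$. Its generator is denoted by $\Delta$, and $\|f\|_\F^2=\|f\|^2+\E(f)$. We recall from \cite{FOT} that $\F_b=\F\cap L^\infty$ is an algebra and that $R=(1-\Delta)^{-1}$ is a contraction of $L^\infty$. Our test functions are taken from
$$
\D=R(L^\infty)\subset\F_b .
$$
Both $\D$ and $R(\D)$ are dense in $\F$. Constants $C$ do not depend on $n$.

For functions $f_n$ on $V_n$ we write $f_n\wto f$ if $f_n\to f$ in $L^2$ and
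\begin{equation}\label{bdd}
\sup_n\big(\|f_n\|_{L^\infty}+\E_n(f_n)\big)<\infty .
\end{equation}
We write $f_n\sto f$ if in addition $\E_n(f_n)\to\E(f)$.

\begin{assumption}\label{ass}
The forms $\E_n$ and $\E$ have the following properties.
\begin{itemize}
\item[(A1)] Every sequence which satisfies \eqref{bdd} is relatively compact in $L^2$.
\item[(A2)] If $f_n\wto f$ along a subsequence, then $f\in\F_b$ and $\E(f)\leq\liminf\E_n(f_n)$. For every $f\in\F_b$ there is a sequence $f_n\sto f$.
\item[(A3)] $\E(\cos f)+\E(\sin f)=\E(f)$ for all $f\in\F_b$.
\end{itemize}
\end{assumption}

\begin{remark}
Conditions (A1), (A2) are a version for bounded functions of the compact convergence of forms in \cite{Mo}. By truncation one may take $\|f_n\|_{L^\infty}\leq\|f\|_{L^\infty}$ in the second part of (A2). Condition (A3) holds for every strongly local regular Dirichlet form, by the chain rule \cite[Section 3.2]{FOT}.
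\end{remark}

Assumption~\ref{ass} is in force until the end of Section~\ref{sec_conv}. In part (iii) of the next lemma, a bound on the discrete Laplacian yields convergence of the energy by the argument used for finite elements in \cite[Lemma 4.2]{BH}.

\begin{lemma}\label{lem_forms}
\begin{itemize}
\item[(i)] If $f_n\sto f$ and $v_n\wto v$, then $\E_n(f_n,v_n)\to\E(f,v)$.
\item[(ii)] If $f_n\sto f$ and $g_n\sto g$, then $f_ng_n\sto fg$ and $\Sigma_n[|\nabla f_n|^4]\to0$.
\item[(iii)] For $\phi=Rg\in\D$ let $\phi_n=(1-\Delta_n)^{-1}\pi_ng$. Then $\phi_n\sto\phi$ and $\|\Delta_n\phi_n\|_{L^\infty}\leq2\|g\|_{L^\infty}$.
\item[(iv)] Sets which are bounded in $\F$ and in $L^\infty$ are relatively compact in $L^2$.
\end{itemize}
\end{lemma}
\begin{proof}
i) By (A2) for $f_n+sv_n$ we have $2s\E(f,v)\leq\liminf2s\E_n(f_n,v_n)+Cs^2$. We divide by $|s|$ and let $s\to0$ from both sides. It follows in particular that $\sto$ is preserved under linear combinations.

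ii) For $s\in\R$, (A3) gives
$$
\E_n(\cos sf_n)+\E_n(\sin sf_n)=\Sigma_n[2-2\cos(s\nabla f_n)]\leq s^2\E_n(f_n)\to\E(\cos sf)+\E(\sin sf).
$$
Together with (A2) this shows that $\cos sf_n\sto\cos sf$, $\sin sf_n\sto\sin sf$, and that the gap in the inequality tends to zero. Since $a^2-2+2\cos a\geq a^4/C$ on bounded intervals, we obtain $\Sigma_n[|\nabla f_n|^4]\to0$. On a bounded interval containing all values of the $f_n$, the function $a\mapsto a^2$ is the $C^1$-limit of trigonometric polynomials $T_k$. We have $T_k(f_n)\sto T_k(f)$, while $\sup_n\E_n(f_n^2-T_k(f_n))$ and $\E(f^2-T_k(f))$ tend to zero as $k\to\infty$. Hence $f_n^2\sto f^2$, and the claim follows by polarization.

iii) The maximum principle gives $\|\phi_n\|_{L^\infty}\leq\|g\|_{L^\infty}$, and thus the bound on $\Delta_n\phi_n$. Since $\E_n(\phi_n)=(g-\phi_n,\phi_n)$, the sequence satisfies \eqref{bdd}. By (A2) and (i), each of its limit points $\tilde\phi$ solves $\E(\tilde\phi,v)+(\tilde\phi,v)=(g,v)$ for all $v\in\F_b$. Hence $\phi_n\to\phi$ in $L^2$ by (A1), and $\E_n(\phi_n)\to(g-\phi,\phi)=\E(\phi)$.

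iv) Given a sequence $v_k$ in such a set, (A2) provides $n_1<n_2<\dots$ and functions on $V_{n_k}$ which satisfy \eqref{bdd} and are within $1/k$ of $v_k$ in $L^2$. Now (A1) applies.
\end{proof}

For $\phi\in\D$, the symbol $\phi_n$ always denotes the sequence from (iii). For $f,g,v\in\F_b$ we define
$$
\Gamma(f;g,v)=\tfrac12\big[\E(fg,v)+\E(fv,g)-\E(gv,f)\big].
$$
For the Euclidean Dirichlet integral this equals $\sum_j\int f\,\partial_jg\,\partial_jv$. By \eqref{prod}, the same expression for $\E_n$ is $\Gamma_n(f;g,v)=\Sigma_n[\bar f\,\nabla g\,\nabla v]$.

\begin{lemma}\label{lem_gamma}
\begin{itemize}
\item[(i)] If $f_n\wto f$, $g_n\wto g$, $v_n\wto v$, and two of these sequences converge in the sense $\sto$, then $\Gamma_n(f_n;g_n,v_n)\to\Gamma(f;g,v)$.
\item[(ii)] If two arguments of $\Gamma$ are fixed in $\D$, then $\Gamma$ is continuous in the third one with respect to $\|\cdot\|_\F$.
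\item[(iii)] For $f,g,v\in\F_b$ and $\phi\in\D$ we have
\begin{align}
\Gamma(f;g,v)^2&\leq\Gamma(f^2;g,g)\,\E(v)\leq\|f\|_{L^\infty}^2\,\E(g)\,\E(v),\label{cs}\\
\Gamma(f^2;\phi,\phi)&\leq C_\phi\|f\|_\F^2 .\label{hardy}
\end{align}
\end{itemize}
\end{lemma}
\begin{proof}
i) By \eqref{prod} and Lemma~\ref{lem_forms}(ii), each term of $\Gamma_n$ is a pairing as in Lemma~\ref{lem_forms}(i).

ii) If $v$ is the free argument and $f,g\in\D$, then each term is of the form $\E(fg,v)$ or $\E(fv,g)=-(v,f\Delta g)$.

iii) The discrete version of \eqref{cs} follows from the Cauchy--Schwarz inequality and $\bar f^2\leq\overline{f^2}$. Next, for $I=\Gamma_n(f_n^2;\phi_n,\phi_n)$ we get from \eqref{prod} that
$$
I=-(f_n^2\phi_n,\Delta_n\phi_n)-2\Sigma_n[\bar\phi_n\bar f_n\nabla f_n\nabla\phi_n]\leq C_\phi\big(\|f_n\|^2+I^{1/2}\E_n(f_n)^{1/2}\big).
$$
Hence $I\leq C_\phi(\|f_n\|^2+\E_n(f_n))$. Both estimates pass to the limit by (A2), Lemma~\ref{lem_forms}(ii) and (i).
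\end{proof}

\subsection{Weak solution}
The indices $a,b,c$ run from $1$ to $3$, and we sum over $b,c$ in expressions containing $\epsilon_{abc}$. For $m\in\F_b^3$ and $\phi\in\F_b$ we define $B(m;\phi)\in\R^3$ by
$$
B^a(m;\phi)=-\epsilon_{abc}\,\E(\phi\,m^b,m^c)=-\epsilon_{abc}\,\Gamma(m^b;\phi,m^c).
$$
If $m$ lies in the domain of $\Delta$, then $B(m;\phi)=(m\times\Delta m,\phi)$. By \eqref{cs},
\begin{equation}\label{bbound}
|B(m;\phi)|\leq C\,\E(\phi)^{1/2}\E(m)^{1/2}\qquad\text{if }|m|\leq1 .
\end{equation}

\begin{definition}\label{def_weak}
A map $m\in C([0,\infty);L^2(X;\R^3))$ is a weak solution of \eqref{ll} if
\begin{itemize}
\item[(i)] $|m(t)|=1$ a.e.\ and $m(t)\in\F^3$ for all $t\geq0$, and $\sup_t\E(m(t))<\infty$,
\item[(ii)] for all $\phi\in\F_b$ and $t\geq0$,
\begin{equation}\label{weak}
(m(t),\phi)-(m(0),\phi)=\int_0^tB(m(s);\phi)\dd s .
\end{equation}
\end{itemize}
\end{definition}

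On a Euclidean domain with $\F=H^1$ this is the usual weak form of $\partial_tm=\sum_j\partial_j(m\times\partial_jm)$ with Neumann boundary conditions.

\section{The quantum spin system}\label{sec_spin}

Let $H_n$ be the Hamiltonian \eqref{schr} on $V_n$. We let it act on $\mathcal H_n=(\C^2)^{\otimes V_n}\otimes\mathcal K_n$, where $\mathcal K_n$ is any finite dimensional Hilbert space on which all operators act trivially. By purification, unit vectors in $\mathcal H_n$ then account for mixed states as well. The inner product $\langle\cdot,\cdot\rangle$ of $\mathcal H_n$ is linear in the second argument.

For $e=(x,y)$, the operator $Q_e=Q_{xy}=\frac14(1-\sigma_x\cdot\sigma_y)$ is the projection onto the singlet state of the two spins, and $1-2Q_e$ exchanges them. We put $Q_{xx}=0$. The rescaled energy and two related quantities are
$$
h_n=\frac4NH_n=8\,\Sigma_n[Q],\qquad r_n=(1+h_n)^{-1},\qquad \|\psi\|_*^2=\langle\psi,(1+h_n)\psi\rangle .
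$$
In a product state with spin directions $m:V_n\to\mathbb S^2$ the expectation of $h_n$ is $\E_n(m)$. The evolution preserves $\|\cdot\|_*$. The magnetization tested with $\phi\in L^1$ is
$$
M_n(\phi)=\frac1N\sum_x(\pi_n\phi)(x)\,\sigma_x,\qquad\text{so that}\quad\|M_n^a(\phi)\|\leq\|\phi\|_{L^1}.
$$
The commutation relations give $i[H_n,\sigma_x]=\sum_y\omega_{xy}\,\sigma_x\times\sigma_y$. For $\phi$ on $V_n$ we thus obtain the conservation law
\begin{equation}\label{current}
J_n(\phi):=i[H_n,M_n(\phi)]=-\Sigma_n[\nabla\phi\ \sigma_x\times\sigma_y].
\end{equation}

We call a self-adjoint operator $A$ \emph{odd} at $e$ if it anticommutes with $1-2Q_e$. Examples are the components of $\nabla\sigma=\sigma_y-\sigma_x$ and of $\sigma_x\times\sigma_y$. In this case $A=Q_eA+AQ_e$, and therefore
\begin{equation}\label{odd}
|\langle\psi',A\psi\rangle|\leq\|Q_e\psi'\|\,\|A\psi\|+\|A\psi'\|\,\|Q_e\psi\| .
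\end{equation}

\begin{lemma}\label{lem_est}
Let $\psi,\psi'\in\mathcal H_n$, let $s(x)=\langle\psi',\sigma_x\psi\rangle$, and let $\phi$ be a function on $V_n$. Then
\begin{align}
\|s\|_{L^\infty}+\E_n(s)^{1/2}&\leq C\|\psi'\|_*\|\psi\|_*,\label{est1}\\
|\langle\psi',J_n(\phi)\psi\rangle|&\leq C\,\E_n(\phi)^{1/2}\|\psi'\|_*\|\psi\|_*,\label{est2}\\
\|M^a_n(\phi)\psi\|_*&\leq C\big(\|\phi\|_{L^\infty}+\E_n(\phi)^{1/2}\big)\|\psi\|_*,\label{est3}\\
\|[r_n,M^a_n(\phi)]\|&\leq CN^{-1}\E_n(\phi)^{1/2}.\label{est4}
\end{align}
\end{lemma}
\begin{proof}
The first two bounds follow from \eqref{odd}, from $8\Sigma_n[\|Q\psi\|^2]\leq\|\psi\|_*^2$ and from the Cauchy--Schwarz inequality. The operator $M_n(\phi)-\frac1{2N}\nabla\phi\,\nabla\sigma$ commutes with $Q_e$. Hence
$$
\|Q_eM^a_n(\phi)\psi\|\leq\|\phi\|_{L^\infty}\|Q_e\psi\|+2N^{-1}|\nabla\phi|\,\|\psi\|,
$$
which implies \eqref{est3}. Finally, $[r_n,M_n(\phi)]=\frac{4i}Nr_nJ_n(\phi)r_n$ and $\|r_n\psi\|_*\leq\|\psi\|$, so that \eqref{est4} follows from \eqref{est2}.
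\end{proof}

Let $Z$ be the set of pairs $(m,r)$ with $m\in L^2(X;\R^3)$, $|m|\leq1$ a.e., and $r\in[0,1]$. With the weak topology in $m$ it is compact and metrizable. An \emph{observable} $P$ is a complex noncommutative polynomial in symbols $r$ and $M^a(\phi)$, $\phi\in\D$. Substituting $r_n$ and $M_n^a(\phi_n)$ we obtain an operator $P_n$. Substituting $r$ and $(m^a,\phi)$ we obtain a function on $Z$, again denoted by $P$. These functions are dense in $C(Z)$.

A sequence $\psi_n\in\mathcal H_n$, not necessarily normalized, is \emph{admissible} if $\sup_n\|\psi_n\|_*<\infty$. We say that it has the \emph{limit law} $\nu$, a finite measure on $Z$, if
\begin{equation}\label{law}
\langle\psi_n,P_n\psi_n\rangle\to\int P\dd\nu\qquad\text{for all observables }P .
\end{equation}
By density, \eqref{law} then extends to polynomials in $M_n^a(\phi)$ with $\phi\in L^1$.

\begin{lemma}\label{lem_law}
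Every admissible sequence has a subsequence with a limit law. If $\psi_n$ is admissible with limit law $\nu$ and $P$ is an observable, then $P_n\psi_n$ is admissible with limit law $|P|^2\nu$, and
\begin{equation}\label{onepoint}
\big(x\mapsto\langle P_n\psi_n,\sigma_x\psi_n\rangle\big)\wto\int\overline P\,m\dd\nu .
\end{equation}
\end{lemma}
\begin{proof}
Consider the $C^*$-algebra of bounded sequences of operators on $\mathcal H_n$ modulo sequences which tend to zero in norm. Let $\mathcal A$ be the unital subalgebra generated by $(r_n)$ and $(M^a_n(\phi))$, $\phi\in L^1$. It is separable. For $\phi\in\D$ the sequences $M_n(\phi)$ and $M_n(\phi_n)$ define the same element. Hence $\mathcal A$ is commutative, by \eqref{est4} and the bound $\|[M_n^a(\phi),M_n^b(\phi')]\|\leq2N^{-1}\|\phi\|_{L^\infty}\|\phi'\|_{L^\infty}$. Since
$$
\Big\|\sum_aM_n^a(\phi^a)\Big\|\leq\int|(\phi^1,\phi^2,\phi^3)|\dd\mu,
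$$
every character of $\mathcal A$ is given by a point of $Z$. Along a subsequence, $\langle\psi_n,\cdot\,\psi_n\rangle$ converges to a positive functional on $\mathcal A$, and the Riesz theorem yields $\nu$.

The assertion on $P_n\psi_n$ follows from \eqref{est3} and \eqref{law}. The functions in \eqref{onepoint} satisfy \eqref{bdd} by \eqref{est1}, and they converge weakly in $L^2$ by \eqref{law}. By (A1) they converge in norm.
\end{proof}

\section{Convergence of the quantum dynamics}\label{sec_conv}

In the lemmas of this section, $\psi_n$ is an arbitrary admissible sequence with a limit law $\nu$. We first recover the sphere constraint.

\begin{lemma}\label{lem_sphere}
For $\nu$-almost every $(m,r)$ we have $|m|=1$ a.e.\ in $X$.
\end{lemma}
\begin{proof}
i) For a matrix $p$ on $V_n$ put $D(p)=\sum_{x,y}p(x,y)Q_{xy}$, and let $p_t$ be the matrix of $e^{t\Delta_n}$. We need the comparison
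\begin{equation}\label{heat}
\frac4ND(p_t)\leq t\,h_n ,
\end{equation}
cf.\ \cite[Proposition 3]{HKS} and \cite{AK}, and we recall its proof. The octopus inequality \cite[Theorem 2.3]{CLR}, applied to the action of the symmetric group on $\mathcal H_n$, states that
$$
\sum_{y,z\neq x}w_yw_zQ_{yz}\leq2\Big(\sum_{y\neq x}w_y\Big)\sum_{y\neq x}w_yQ_{xy}\qquad\text{for all }w_y\geq0 .
$$
If $p$ is symmetric and stochastic, we separate the terms with $y=x$ or $z=x$ and get
$$
D(p^2)=\sum_{x,y,z}p(x,y)p(x,z)Q_{yz}\leq\sum_x\big[2p(x,x)+2(1-p(x,x))\big]\sum_yp(x,y)Q_{xy}=2D(p).
$$
Thus $D(p_t)\leq2^kD(p_{t/2^k})\to tD(\omega)=tNh_n/4$ as $k\to\infty$, which is \eqref{heat}.

Let $T_t=e^{t\Delta_n}\pi_n$ and consider the Hilbert space valued function $F(x)=(\sigma^a_x\psi_n)_{a=1}^3$, which has constant norm $\sqrt3\|\psi_n\|$. Since $\sigma_x\cdot\sigma_y\geq1-4Q_{xy}$ for all $x,y$, we deduce that
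\begin{equation}\label{lower}
\|T_tF\|^2=\frac1N\sum_{x,y}p_{2t}(x,y)\langle\psi_n,\sigma_x\cdot\sigma_y\,\psi_n\rangle\geq\|\psi_n\|^2-2t\langle\psi_n,h_n\psi_n\rangle .
\end{equation}

ii) Let $\Pi_k$ be conditional expectations with respect to finite partitions of $X$, such that $\Pi_k\to1$ strongly on $L^2$. We claim that for fixed $t>0$
$$
\varepsilon_k:=\limsup_{n\to\infty}\|T_t(1-\Pi_k)\|_{L^\infty\to L^2}\to0\qquad\text{as }k\to\infty .
$$
Indeed, let $k_j,n_j\to\infty$, $|f_j|\leq1$ and $v_j=(1-\Pi_{k_j})f_j$. Then $v_j\to0$ weakly in $L^2$. The functions $T_{2t}v_j$ on $V_{n_j}$ satisfy \eqref{bdd}, so they are relatively compact. Hence $\|T_tv_j\|^2=(v_j,T_{2t}v_j)\to0$, which proves the claim.

By the little Grothendieck inequality \cite[Section 5]{Pi}, every bounded operator $T:L^\infty\to L^2$ satisfies $\sum_i\|Tf_i\|^2\leq\frac\pi2\|T\|^2\|\sum_if_i^2\|_{L^\infty}$. We apply this to $T_t(1-\Pi_k)$ and the real coordinates of $F$, and find
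$$
\limsup_n\|T_tF\|\leq\limsup_n\|\Pi_kF\|+C\varepsilon_k .
$$
With a sum over the sets $A$ of the $k$-th partition, we have
$$
\|\Pi_kF\|^2=\sum_{A}\sum_a\mu(A)^{-1}\|M_n^a(1_A)\psi_n\|^2\to\int\|\Pi_km\|^2\dd\nu\leq\int\|m\|^2\dd\nu .
$$
We insert this in \eqref{lower} and let $k\to\infty$ and then $t\to0$. The result is $\int\|m\|^2\dd\nu\geq\nu(Z)$. As $|m|\leq1$, the lemma follows.
\end{proof}

Next we bound the energy of $m$. The factor $2$ below will be removed in Lemma~\ref{lem_current}.

\begin{lemma}\label{lem_energy}
We have
\begin{equation}\label{rbound}
\int(r^{-1}-1)\dd\nu\leq\liminf_n\langle\psi_n,h_n\psi_n\rangle,
\end{equation}
and $\nu$-almost everywhere $m\in\F^3$ and $\E(m)\leq2(r^{-1}-1)$.
\end{lemma}
\begin{proof}
Since $\sum_{j=1}^k(1-r_n)^j\leq h_n$, the bound \eqref{rbound} follows from \eqref{law} and monotone convergence. In particular $r>0$ almost everywhere.

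Let $f\in\D^3$ and $s_n(x)=\langle\psi_n,\sigma_x\psi_n\rangle$. We apply \eqref{odd} to $A=\nabla f_n\cdot\nabla\sigma$ and use Young's inequality to get
$$
2\E_n(s_n,f_n)\leq\langle\psi_n,h_n\psi_n\rangle+\tfrac12\Sigma_n\big[\|\nabla f_n\cdot\nabla\sigma\,\psi_n\|^2\big].
$$
By \eqref{onepoint} and Lemma~\ref{lem_forms}(i), the left-hand side tends to $-2\int(m,\Delta f)\dd\nu$. Suppose that $\lambda>0$ is such that
\begin{equation}\label{lambda}
\limsup_n\tfrac12\Sigma_n\big[\|\nabla f_n\cdot\nabla\sigma\,\psi_n\|^2\big]\leq\lambda\,\nu(Z)\,\E(f)
\end{equation}
for all $f\in\D^3$ and all admissible sequences with a limit law. This is the case for $\lambda=2$, because $\|\xi\cdot\nabla\sigma\|\leq2|\xi|$ for $\xi\in\R^3$. We replace $\psi_n$ by $r_nP_n\psi_n$ and note that $r_nh_nr_n=r_n(1-r_n)$. This gives
$$
\int|P|^2r^2\big[-2(m,\Delta f)-\lambda\E(f)\big]\dd\nu\leq\int|P|^2r(1-r)\dd\nu
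$$
for all observables $P$. Hence $-2(m,\Delta f)-\lambda\E(f)\leq r^{-1}-1$ almost everywhere. We take the supremum over $f=Rg$, where $g$ runs through a countable set of bounded functions which is dense in $L^2(X;\R^3)$. By the spectral theorem we arrive at
\begin{equation}\label{lambda2}
m\in\F^3\quad\text{and}\quad\E(m)\leq\lambda(r^{-1}-1)\qquad\nu\text{-a.e.}
\end{equation}
\end{proof}

For classical spins one has $m_x\times m_y=\bar m\times\nabla m$. The following lemma replaces this identity.

\begin{lemma}\label{lem_two}
For $u\in\R^3$ define operators on the space $\C^2\otimes\C^2$ of two spins $x,y$ by
$$
W(u)=\sigma_x\times\sigma_y-u\times\nabla\sigma,\qquad Y(u)=1-2u\cdot\bar\sigma+|u|^2 .
$$
Then, for all $\xi\in\R^3$ and $\delta>0$,
$$
\sum_aW^a(u)^2\leq12\,Y(u),\qquad(\xi\cdot\nabla\sigma)^2\leq|\xi|^2\Big(2+2\delta+\frac{Y(u)}{2\delta}\Big).
$$
\end{lemma}
\begin{proof}
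Both sides of both inequalities commute with $Q_{xy}$, so we may treat the singlet and the triplet space separately. Let $\Omega$ be the normalized singlet, so that $\sigma_x\Omega=-\sigma_y\Omega$. The map $\tau(\zeta)=(\zeta\cdot\sigma_y)\Omega$ is an isometry of $\C^3$ onto the triplet space. From $\sigma^a\sigma^b=\delta_{ab}+i\sum_c\epsilon_{abc}\sigma^c$ (no sum over $b$) we get
$$
\nabla\sigma^a\,\Omega=2\tau(\mathbf e_a),\qquad(\sigma_x\times\sigma_y)^a\,\Omega=2i\tau(\mathbf e_a),\qquad(u\cdot\bar\sigma)\,\tau(\zeta)=\tau(iu\times\zeta),\qquad\bar\sigma\,\Omega=0 .
$$
Thus $W^a\Omega=2\tau(i\mathbf e_a-\mathbf e_a\times u)$ and $Y\Omega=(1+|u|^2)\Omega$. Hence $\sum_a\|W^a\Omega\|^2=12+8|u|^2$ and $\|\xi\cdot\nabla\sigma\,\Omega\|^2=4|\xi|^2$. This proves both inequalities on the singlet space.

Odd operators map the triplet space into $\C\Omega$. By self-adjointness,
$$
W^a\tau(\zeta)=-2(i\zeta+u\times\zeta)^a\,\Omega,\qquad(\xi\cdot\nabla\sigma)\,\tau(\zeta)=2(\xi\cdot\zeta)\,\Omega .
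$$
On the triplet space we therefore have $\sum_a(W^a)^2=4(1-u\cdot\bar\sigma)^2\leq4Y$, where we used $(u\cdot\bar\sigma)^2\leq|u|^2$. Finally, let $|\zeta|=1$. After a change of phase, $\zeta=p+iq$ with orthogonal $p,q\in\R^3$ and $|p|\geq|q|$. Then
$$
\upsilon:=\langle\tau(\zeta),Y\tau(\zeta)\rangle=1-4u\cdot(p\times q)+|u|^2\geq1-4|p|^2|q|^2=(|p|^2-|q|^2)^2 .
$$
It follows that $4|\xi\cdot\zeta|^2\leq4|\xi|^2|p|^2\leq|\xi|^2(2+2\sqrt\upsilon)$, and we conclude by Young's inequality.
\end{proof}

We now substitute a smoothed spin field for $u$. Choose an orthonormal basis $(f_j)$ of $\F$ contained in $R(\D)$, and let $g_j=(1-\Delta)f_j\in\D$. Then $K_\ell v=\sum_{j\leq\ell}(v,g_j)f_j$ is an orthogonal projection in $\F$. By Lemma~\ref{lem_energy} and dominated convergence,
\begin{equation}\label{eta}
\eta_\ell:=\int\|m-K_\ell m\|_\F^2\dd\nu\to0\qquad\text{as }\ell\to\infty .
\end{equation}
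For triples of operators let $(A\wedge A')^a=\frac12\epsilon_{abc}(A^bA'^c+A'^cA^b)$. For fixed $\ell$ and $e=(x,y)$ we define
\begin{gather*}
u_e=\sum_{j\leq\ell}\bar f_{j,n}\,M_n(g_{j,n}),\qquad W_e=\sigma_x\times\sigma_y-u_e\wedge\nabla\sigma,\\
Y_e=\|\psi_n\|^2-2\re\sum_a\langle u_e^a\psi_n,\bar\sigma^a\psi_n\rangle+\sum_a\|u_e^a\psi_n\|^2 .
\end{gather*}

\begin{lemma}\label{lem_repl}
The components of $W_e$ are odd at $e$. For fixed $\ell$ and $\delta>0$ there are $\varepsilon_n\to0$ such that, for all $e$ and $\xi\in\R^3$,
\begin{align}
\sum_a\|W_e^a\psi_n\|^2&\leq12\,Y_e+\varepsilon_n,\label{repl1}\\
\|\xi\cdot\nabla\sigma\,\psi_n\|^2&\leq|\xi|^2\Big((2+2\delta)\|\psi_n\|^2+\frac{Y_e}{2\delta}+\varepsilon_n\Big).\label{repl2}
\end{align}
Moreover, for $\phi\in\D$ and with $C_\phi$ independent of $\ell$,
\begin{equation}\label{repl3}
\limsup_n\Sigma_n\big[|\nabla\phi_n|^2\,Y_e\big]\leq C_\phi\,\eta_\ell .
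\end{equation}
\end{lemma}
\begin{proof}
i) We have $u_e=\sum_z\alpha_z\sigma_z$ with $|\alpha_z|\leq C_\ell/N$. Let $u_e'$ be the same sum without the terms $z=x,y$. Since $\sigma_x\wedge\sigma_x=0$,
$$
W_e=(1-\alpha_x-\alpha_y)\,\sigma_x\times\sigma_y-u_e'\times\nabla\sigma ,
$$
which is odd. The components of $u'_e$ are bounded by $C_\ell$ and act trivially on the spins $x,y$. Their commutators and $u_e-u_e'$ are $O(1/N)$ in norm, uniformly in $e$.

Take any sequence of pairs $e_n$ and of unit vectors $\xi_n$, and write $\mathcal H_n=\C^4\otimes\mathcal H_n'$, where $\C^4$ carries the two spins of $e_n$. Modulo null sequences, the components of $(u'_{e_n})$ and $(\xi_n)$ generate a commutative $C^*$-algebra, which consists of the continuous functions on their joint spectrum. We insert these elements for $u$ and $\xi$ in either inequality of Lemma~\ref{lem_two}. The difference of the two sides becomes a function on the joint spectrum with values in the nonnegative $4\times4$ matrices. Hence the negative part of any self-adjoint sequence representing it tends to zero in norm. As $e_n$ and $\xi_n$ were arbitrary, \eqref{repl1} and \eqref{repl2} follow.

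ii) Let
$$
s_{j,n}(x)=\re\sum_a\langle M_n^a(g_{j,n})\psi_n,\sigma_x^a\psi_n\rangle,\qquad G_{jk,n}=\re\sum_a\langle M_n^a(g_{j,n})\psi_n,M_n^a(g_{k,n})\psi_n\rangle .
$$
By \eqref{law}, \eqref{onepoint} and Lemma~\ref{lem_sphere},
$$
w_n:=\|\psi_n\|^2-2\sum_{j\leq\ell}f_{j,n}s_{j,n}+\sum_{j,k\leq\ell}G_{jk,n}f_{j,n}f_{k,n}\ \wto\ w:=\int|m-K_\ell m|^2\dd\nu .
$$
The integral exists as a Bochner integral in $\F$, since the norm of the integrand is at most $C_\ell\|m\|_\F$. The matrix $(G_{jk,n})$ is nonnegative, so that \eqref{prod} yields
$$
Y_e=\bar w_n+\frac12\sum_j\nabla f_{j,n}\nabla s_{j,n}-\frac14\sum_{j,k}G_{jk,n}\nabla f_{j,n}\nabla f_{k,n}\leq\bar w_n+C_\ell\sum_{j\leq\ell}|\nabla s_{j,n}| .
$$
By Lemma~\ref{lem_forms}(ii),
$$
\Sigma_n\big[|\nabla\phi_n|^2|\nabla s_{j,n}|\big]\leq\Sigma_n\big[|\nabla\phi_n|^4\big]^{1/2}\E_n(s_{j,n})^{1/2}\to0 .
$$
Finally, the three parts of Lemma~\ref{lem_gamma} give
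$$
\Sigma_n\big[|\nabla\phi_n|^2\bar w_n\big]\to\Gamma(w;\phi,\phi)=\int\Gamma\big(|m-K_\ell m|^2;\phi,\phi\big)\dd\nu\leq C_\phi\,\eta_\ell .
$$
This proves \eqref{repl3}.
\end{proof}

We can now identify the current and obtain the sharp energy bound.

\begin{lemma}\label{lem_current}
We have $\E(m)\leq r^{-1}-1$ for $\nu$-almost every $(m,r)$. For all $\phi\in\D$ and all observables $P,P'$,
\begin{equation}\label{limcurrent}
\langle P_n\psi_n,J_n(\phi_n)P_n'\psi_n\rangle\to\int\overline P\,P'\,B(m;\phi)\dd\nu .
\end{equation}
\end{lemma}
\begin{proof}
i) By \eqref{repl2} with $\xi=\nabla f_n$ and by \eqref{repl3}, the left-hand side of \eqref{lambda} is at most
$$
(1+\delta)\,\nu(Z)\,\E(f)+C_f\,\eta_\ell/\delta .
$$
We let $\ell\to\infty$ and then $\delta\to0$. Thus \eqref{lambda}, and with it \eqref{lambda2}, holds for $\lambda=1$.

ii) By polarization we may assume $P=P'$, and by Lemma~\ref{lem_law} we may then assume $P=1$. Using \eqref{current} we split
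$$
\langle\psi_n,J^a_n(\phi_n)\psi_n\rangle=-\Sigma_n\big[\nabla\phi_n\langle\psi_n,W^a_e\psi_n\rangle\big]-\Sigma_n\big[\nabla\phi_n\langle\psi_n,(u_e\wedge\nabla\sigma)^a\psi_n\rangle\big]=:I_n+II_n .
$$
Since $W_e^a$ is odd, \eqref{odd} gives
$$
|I_n|\leq2\,\Sigma_n\big[\|Q\psi_n\|^2\big]^{1/2}\,\Sigma_n\big[|\nabla\phi_n|^2\|W_e^a\psi_n\|^2\big]^{1/2}.
$$
Hence $\limsup_n|I_n|\leq C\eta_\ell^{1/2}$ by \eqref{repl1} and \eqref{repl3}, with $C$ independent of $\ell$. For the second term we note from \eqref{onepoint} that
$$
s^{bc}_{j,n}:=\big(x\mapsto\re\langle M_n^b(g_{j,n})\psi_n,\sigma_x^c\psi_n\rangle\big)\wto\int(m^b,g_j)\,m^c\dd\nu .
$$
Therefore Lemma~\ref{lem_gamma}(i),(ii) implies
$$
II_n=-\epsilon_{abc}\sum_{j\leq\ell}\Gamma_n\big(f_{j,n};\phi_n,s_{j,n}^{bc}\big)\to-\int\epsilon_{abc}\,\Gamma(K_\ell m^b;\phi,m^c)\dd\nu .
$$
By \eqref{cs} and \eqref{hardy}, this limit differs from $\int B^a(m;\phi)\dd\nu$ by at most $C\eta_\ell^{1/2}(\int\E(m)\dd\nu)^{1/2}$. The claim follows from \eqref{eta}.
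\end{proof}

We use the superposition principle in the following form \cite[Theorem 7.1]{AT}. Let $v=(v_i)$ be a Borel vector field on $\R^{\mathbb N}$. Let $(\nu_t)_{t\in[0,1]}$ be a weakly continuous family of probability measures with $\int_0^1\!\int|v_i|\dd\nu_t\dd t<\infty$ for each $i$. Suppose that
\begin{equation}\label{liouville}
\int P\dd\nu_t-\int P\dd\nu_0=\int_0^t\!\!\int\sum_iv_i\,\partial_iP\dd\nu_s\dd s
\end{equation}
for all $t$ and all $P\in C_b^1$ depending on finitely many coordinates. Then there is a random continuous curve $\gamma$ such that $\gamma(t)$ has the law $\nu_t$ for each $t$, and almost surely $\gamma_i(t)=\gamma_i(0)+\int_0^tv_i(\gamma(s))\dd s$ for all $i$ and $t$. By concatenating such curves, conditionally on their endpoints, one obtains the same statement on $[0,\infty)$.

\begin{theorem}[Convergence]\label{thm_conv}
Suppose that Assumption~\ref{ass} holds. Let $\psi_n\in\mathcal H_n$ be unit vectors with $\sup_n\langle\psi_n,h_n\psi_n\rangle<\infty$, and let $\psi_n(t)=e^{-itH_n}\psi_n$. Then every subsequence has a further subsequence for which there is a random weak solution $m$ of \eqref{ll}, defined for all $t\geq0$, with the following properties.
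\begin{itemize}
\item[(i)] For all $k\in\mathbb N$, $a_1,\dots,a_k\in\{1,2,3\}$ and $\phi_1,\dots,\phi_k\in L^1$, locally uniformly in $t\geq0$,
$$
\big\langle\psi_n(t),M_n^{a_1}(\phi_1)\cdots M_n^{a_k}(\phi_k)\,\psi_n(t)\big\rangle\to\mathbb E\prod_{i=1}^k\big(m^{a_i}(t),\phi_i\big).
$$
\item[(ii)] Along this subsequence, $\displaystyle\mathbb E\,\sup_{t\geq0}\E(m(t))\leq\liminf_n\langle\psi_n,h_n\psi_n\rangle$.
\end{itemize}
\end{theorem}
\begin{proof}
Let $P$ be an observable. As $r_n$ commutes with $H_n$, the Leibniz rule and \eqref{current} express the time derivative of $\langle\psi_n(t),P_n\psi_n(t)\rangle$ as a finite sum of terms
\begin{equation}\label{terms}
\langle P_n'\psi_n(t),J_n^a(\phi_n)P_n''\psi_n(t)\rangle .
\end{equation}
These are bounded uniformly in $n$ and $t$ by \eqref{est2}, \eqref{est3} and the conservation of $\|\cdot\|_*$. By Lemma~\ref{lem_law} we find a subsequence along which $\psi_n(t)$ has a limit law for every rational $t$. By the uniform Lipschitz bound, all expectations of observables then converge locally uniformly in $t$. Hence $\psi_n(t)$ has a limit law $\nu_t$ for every $t\geq0$, and $t\mapsto\nu_t$ is weakly continuous. By Lemmas~\ref{lem_sphere}, \ref{lem_energy} and \ref{lem_current}, each $\nu_t$ is a probability measure concentrated on
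$$
Z'=\{(m,r)\in Z:\ r>0,\ m\in Z_r\},\qquad Z_r=\{m\in\F^3:\ |m|=1,\ \E(m)\leq r^{-1}-1\}.
$$

We embed $Z$ into $\R^{\mathbb N}$ by the coordinates $r$ and $(m^a,f_j)$. Let $v$ be the vector field with the corresponding components $0$ and $B^a(m;f_j)$ on $Z'$, and $v=0$ elsewhere. It is Borel, and by \eqref{bbound} and \eqref{rbound} each component is bounded in $L^1(\nu_t)$, uniformly in $t$. We apply \eqref{limcurrent} to the terms \eqref{terms} at each time and use dominated convergence. This gives \eqref{liouville} for polynomials $P$. Since $Z$ is compact, \eqref{liouville} extends to all cylindrical $C^1$ functions.

Let $(m(t),r(t))$ be the random curve provided by the superposition principle. Almost surely $r(t)=r>0$ is constant and $m(t)\in Z_r$ for all rational $t$. By Lemma~\ref{lem_forms}(iv) and the closedness of $\E$, the set $Z_r$ is compact in the norm of $L^2$. The coordinates therefore map it homeomorphically onto a closed set. It follows that $m(t)\in Z_r$ for all $t$, and that $m$ is continuous with values in $L^2$. The integral equation for the curve is \eqref{weak} with $\phi=f_j$, and it extends to all $\phi\in\F_b$ by \eqref{bbound}. Hence $m$ is a weak solution.

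Property (i) holds because $(m(t),r)$ has the law $\nu_t$. Property (ii) follows from $\sup_t\E(m(t))\leq r^{-1}-1$ and \eqref{rbound}.
\end{proof}

\begin{remark}
By (i), the outcome of a measurement of $\sum_aM_n^a(\phi^a)$ at time $t$ converges in distribution to $\int m(t)\cdot\phi\dd\mu$. Randomness of the limit cannot be avoided in this generality, since $\psi_n$ may describe a mixture of different profiles.
\end{remark}

\begin{remark}
Every $m_0\in\F^3$ with $|m_0|=1$ occurs as a deterministic initial value. This follows by the projection argument of \cite{HKL}. For $|z|\leq\frac12$ let $\rho_z(p)$ be the point where the ray from $z$ through $p$ meets $\mathbb S^2$. Then $|\rho_z(p)-\rho_z(q)|\leq C|p-q|/|p-z|$. Take $v_n\sto m_0$. Averaging over $z\in\R^3$, $|z|\leq\frac12$, we find $z_n$ such that $\E_n(\rho_{z_n}\circ v_n)\leq C\E_n(v_n)$. Moreover, $|\rho_{z_n}\circ v_n-m_0|\leq C|v_n-m_0|$. The product states with spin directions $\rho_{z_n}\circ v_n$ are thus admissible and lead to $m(0)=m_0$.
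\end{remark}

\section{Diluted ferromagnet}\label{sec_perc}

Let $d\geq2$ and let $\mathcal C$ be the infinite cluster of Bernoulli bond percolation on $\mathbb Z^d$ with parameter $p\in(p_c,1]$. Its density is $\theta=\mathbb P(0\in\mathcal C)$. We take
$$
V_n=\mathcal C\cap[0,n)^d,\qquad\omega_{xy}=n^2\ \text{ for open bonds},\qquad\omega_{xy}=0\ \text{ otherwise}.
$$
For the model with unit couplings this corresponds to times of order $n^2$ and energies of order $n^{d-2}$. Let $X=(0,1)^d$ with the Lebesgue measure. By the ergodic theorem, almost surely $N/n^d\to\theta$ and the points $x/n$, $x\in V_n$, become equidistributed. Using optimal transport maps, we identify the vertices with cells of measure $1/N$ in such a way that the map $\iota_n$, which sends the cell of $x$ to $x/n$, converges to the identity in $L^2$.

\subsection{Global convergence}
We rely on two known facts, both of which hold almost surely.
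\begin{itemize}
\item[(P1)] There is a constant $C$ such that for every cube $q\subset\R^d$ of side $\rho$, all sufficiently large $n$ and all $f:\mathcal C\to\R$,
$$
\min_{\alpha\in\R}\sum_{x\in\mathcal C\cap nq}|f(x)-\alpha|^2\leq C(\rho n)^2\sum_{e\subset\mathcal C\cap nq'}|\nabla f|^2 .
$$
Here $q'$ is the concentric cube of side $C\rho$, and $e$ runs over open bonds. This is Barlow's weak Poincar\'e inequality \cite[Theorem 2.18, Lemma 2.19]{Ba}, combined with the comparison of graph and Euclidean distances in \cite{AP}.
\item[(P2)] There is a harmonic map $\Phi:\mathcal C\to\R^d$ with stationary, square integrable increments and $\max_{|x|\leq n}|\Phi(x)-x|=o(n)$. The spatial average of $\nabla\Phi^i\,\nabla\Phi^j$ over the bonds of $\mathcal C$, per unit volume, equals $\mathfrak a\,\delta_{ij}$ with a deterministic $\mathfrak a>0$. See \cite[Theorems 2.1, 2.4 and 4.1]{BP}.
\end{itemize}
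The number $\mathfrak a$ is the effective conductivity.

\begin{theorem}\label{thm_perc}
Let $\kappa=\mathfrak a/\theta$. Almost surely, Assumption~\ref{ass} holds with $\F=H^1(X)$ and $\E(f)=\kappa\int|Df|^2$. Hence Theorem~\ref{thm_conv} applies, and the limit equation is
\begin{equation}\label{llperc}
\partial_tm=\kappa\,m\times\sum_j\partial_j^2m\quad\text{in }X,\qquad\partial_{\mathbf n}m=0\quad\text{on }\partial X .
\end{equation}
\end{theorem}
\begin{proof}
Condition (A3) is the chain rule. For (A1) we divide $X$ into cubes $q$ of side $\rho$. Those with $q'\not\subset X$ have total measure $O(\rho)$, and to the others we apply (P1). If $f_n$ satisfies \eqref{bdd}, we obtain uniformly bounded functions $\alpha_n$, constant on each cube, such that $\limsup_n\|f_n-\alpha_n\circ\iota_n\|^2\leq C\rho$. Since $\|\alpha_n\circ\iota_n-\alpha_n\|\to0$ and $\rho$ is arbitrarily small, the sequence $f_n$ is totally bounded.

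We turn to (A2). Let $\Phi_n=\Phi/n$. If $v_n$ is uniformly bounded and $v_n\to v$ in $L^2$, then
\begin{equation}\label{ergodic}
\Sigma_n\big[\bar v_n\,\nabla\Phi_n^i\,\nabla\Phi_n^j\big]\to\kappa\,\delta_{ij}\int_Xv .
\end{equation}
For $v_n=v\circ\iota_n$ with $v\in C(\overline X)$ this is the ergodic theorem. The general case follows by approximation, because the ergodic theorem also shows that $|\nabla\Phi|^2$ is uniformly integrable over the boxes.

By (P2), $\Phi_n-\iota_n\to0$ and $\nabla\Phi_n\to0$ uniformly on the vertices and the open bonds of $V_n$, respectively. For $f\in C_c^\infty(\R^d)$ we thus have
\begin{equation}\label{chain}
\nabla(f\circ\Phi_n)=\big(\overline{Df\circ\Phi_n}+o(1)\big)\cdot\nabla\Phi_n
\end{equation}
uniformly on open bonds. Hence $f\circ\Phi_n\sto f$ by \eqref{ergodic}.

Now let $v_n\wto v$, $\zeta\in C_c^\infty(X;\R^d)$ and $\zeta_n=\zeta\circ\Phi_n$. For large $n$, $\zeta_n$ vanishes near the boundary of the box. As $\Phi$ is harmonic, $\sum_i\E_n(v_n\zeta_n^i,\Phi^i_n)=0$. By \eqref{prod}, \eqref{ergodic} and \eqref{chain},
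$$
\Sigma_n\big[\nabla v_n\ \bar\zeta_n\cdot\nabla\Phi_n\big]=-\Sigma_n\big[\bar v_n\nabla\zeta_n\cdot\nabla\Phi_n\big]\to-\kappa\int_Xv\operatorname{div}\zeta,\qquad\Sigma_n\big[(\bar\zeta_n\cdot\nabla\Phi_n)^2\big]\to\kappa\|\zeta\|^2 .
$$
The Cauchy--Schwarz inequality yields $v\in H^1$ and $\E(v)\leq\liminf\E_n(v_n)$. Sequences $f_n\sto f$ for general $f\in\F_b$ are now obtained from the smooth case by density, truncation and a diagonal argument.
\end{proof}

For the undiluted lattice we have $\Phi(x)=x$ and $\kappa=1$, and the proof also covers $d=1$.

\subsection{Smooth solutions}
The sharp constant in Theorem~\ref{thm_conv}(ii) allows us to use a relative energy argument, cf.\ \cite{DS} for the damped equation.

\begin{theorem}\label{thm_smooth}
Let $u\in C^\infty([0,T]\times\overline X;\mathbb S^2)$ solve \eqref{llperc}. In the setting of Theorem~\ref{thm_perc}, let $\psi_n$ be unit vectors such that $\langle\psi_n,M_n(\phi)\psi_n\rangle\to(u(0),\phi)$ for all $\phi\in L^1$ and $\limsup_n\langle\psi_n,h_n\psi_n\rangle\leq\E(u(0))$. Then, for all $\phi\in L^1$ and $a=1,2,3$,
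$$
\sup_{0\leq t\leq T}\big\|\big(M^a_n(\phi)-(u^a(t),\phi)\big)\psi_n(t)\big\|\to0 .
$$
The hypotheses hold for the product states with spin directions $u(0,\Phi_n(x))$, where $u(0)$ is extended smoothly, with values in $\mathbb S^2$, to a neighbourhood of $\overline X$.
\end{theorem}
\begin{proof}
The last assertion follows from $u(0)\circ\Phi_n\sto u(0)$. For the first one it suffices to show that every random solution $m$ from Theorem~\ref{thm_conv} coincides with $u$ on $[0,T]$. Since $\mathbb E\,m(0)=u(0)$ and both maps have unit length, $m(0)=u(0)$ almost surely.

We rescale time so that $\kappa=1$, sum over $j$, and put $w=m-u$ and $z=\partial_j\partial_ju$. Equation \eqref{weak} extends to smooth time dependent test functions. Testing with $u$ we find
$$
\frac{\mathrm d}{\mathrm dt}\int m\cdot u=-\int(m\times\partial_jm)\cdot\partial_ju-\int\partial_jm\cdot(u\times\partial_ju)=-\int(w\times\partial_jw)\cdot\partial_ju .
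$$
Testing with $-z$ and using $\partial_{\mathbf n}u=\partial_{\mathbf n}\partial_tu=0$ we find
\begin{align*}
\frac{\mathrm d}{\mathrm dt}\int\partial_jm\cdot\partial_ju&=\int(m\times\partial_jm)\cdot\partial_jz+\int\partial_jm\cdot\partial_j(u\times z)\\
&=\int(w\times\partial_jw)\cdot\partial_jz+\int\partial_j\big(w\cdot(\partial_ju\times z)\big).
\end{align*}
The last integral vanishes by the boundary condition. We have $\|m\|=\|u\|=1$, and Theorem~\ref{thm_conv}(ii) gives $\mathbb E\|Dm(t)\|^2\leq\|Du(0)\|^2=\|Du(t)\|^2$. Expanding $\|w\|_{H^1}^2$ we therefore obtain
$$
\mathbb E\|w(t)\|_{H^1}^2\leq C\int_0^t\mathbb E\|w(s)\|_{H^1}^2\dd s ,
$$
and Gronwall's lemma implies $w=0$.
\end{proof}

\section{Higher spin and fractal graphs}\label{sec_var}

\subsection{Arbitrary fixed spin}
Let $\mathbf S_x$ be spin operators of size $S\in\frac12\mathbb N$, and put
$$
\sigma_x=\mathbf S_x/S,\qquad H_n=S\sum_e\omega_e(1-\sigma_x\cdot\sigma_y),\qquad h_n=2H_n/(SN).
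$$
With these definitions Theorem~\ref{thm_conv}, and hence the results of Section~\ref{sec_perc}, remain true. To see this, we split each cell $x$ into $k=2S$ parts $(x,i)$ of equal measure, which is possible because $\mu$ has no atoms. We join $(x,i)$ and $(y,j)$ with weight $\omega_{xy}/k$ if $x\neq y$, and with weight $n$ if $x=y$. The resulting form satisfies
$$
\E_n'(f)\geq\E_n(\pi_nf)+n\|f-\pi_nf\|^2,\qquad\E_n'(\pi_nf)=\E_n(\pi_nf),
$$
so it fulfils Assumption~\ref{ass} with the same limit. For the spin-$\frac12$ model on the new graph, the subspace of vectors which are symmetric within each cell is invariant. On this subspace $\frac1k\sum_i\sigma_{(x,i)}=\mathbf S_x/S$, and the Hamiltonian, the rescaled energy and the magnetization reduce to those of the spin-$S$ model.

\subsection{The Sierpi\'nski gasket}
Let $X$ be the gasket with its self-similar probability measure, and let $V_n$ be the graph of level $n$ with $\omega_e=N(5/3)^n$ on its bonds. We identify vertices with cells as in Section~\ref{sec_perc}. The standard form $\E$ on $X$ is regular and strongly local, and it has the following properties \cite{Kig}. For $f\in\F$ the energies $\E_n(f|_{V_n})$ increase to $\E(f)$. Every function on $V_n$ has a harmonic extension to $X$ with the same energy and the same supremum norm. Sets of bounded energy are equicontinuous. Conditions (A1), (A2) follow from these facts and the Arzel\`a--Ascoli theorem. Theorem~\ref{thm_conv} thus shows that, on the time scale $5^n$, the ferromagnet on these graphs is described by weak solutions of \eqref{ll} with the Laplacian of the gasket.

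\end{document}
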